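\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ae}{A^{\mathrm{e}}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\PrL}{Pr}
\DeclareMathOperator{\Bord}{Bord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\theoremstyle{definition}
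\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Extending to the point forces semisimplicity above dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider fully extended TQFTs of dimension $d\geqslant 3$ which assign $\Z$- or $\Z_2$-graded dg categories over a field of characteristic zero to closed $(d-2)$-manifolds.
We prove that their algebras of local operators are semisimple, and that for $d=3$ the category assigned to the circle is semisimple.
The only condition on the target is that it depends functorially on the ground ring, as do the Morita category of monoidal dg categories and its higher analogues.

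Thus the non-semisimple extended theories given by Landau-Ginzburg and sigma models have no counterpart in higher dimensions.
In particular, Rozansky-Witten models of compact holomorphic symplectic manifolds cannot be extended to the point with values in any such target.
\end{abstract}

\tableofcontents

\section{Introduction}

A topological quantum field theory is fully extended if it can be computed by cutting manifolds all the way down to points.
In dimension~$d$ this means a symmetric monoidal functor
\begin{equation}
\zz\colon \Bord_d^{\mathrm{fr}} \lra \cC
\end{equation}
from the $(\infty,d)$-category of framed bordisms to some target~$\cC$.
The value on a point is a fully dualisable object of~$\cC$, and the cobordism hypothesis \cite{BD,Lurie} asserts that it determines~$\zz$.

For targets built from ordinary linear categories, such locality forces semisimplicity.
Fully dualisable algebras and fully dualisable finite tensor categories are separable \cite{Lurie,DSPS}.
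Once-extended theories with values in linear categories are semisimple in dimension three \cite{BDSV} and in dimension four \cite{Reutter}.

In dimension two the restriction disappears if one uses derived targets.
Carqueville and Montiel Montoya \cite{CMM} showed that every Landau-Ginzburg model extends to the point as a framed theory, although its algebra of local operators is a Jacobi algebra and typically has nilpotent elements.
The same holds for B-twisted sigma models \cite[Sect.\,4.2]{Lurie}.
In both cases one can assign a smooth and proper $\Z_2$-graded dg category to the point.

\medskip

The natural candidate for a 3-dimensional example is the Rozansky-Witten model \cite{RW} of a compact holomorphic symplectic manifold~$X$.
Its algebra of local operators is $H^\bullet(X,\mathcal O_X)$, and it should assign the $\Z_2$-graded derived category of~$X$ to the circle \cite{RobertsWillerton}.
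A 2-category for the point was proposed in \cite{KRS,KR}, and the expectation that compact models are fully extended is recorded in \cite{BCR}.
Work in this direction includes the 2-dimensional truncations of \cite{BCR} and the sheaf-theoretic models of \cite{SVD,Yiu}.
Derived categories of non-semisimple modular categories give 3-dimensional theories on a restricted class of bordisms \cite{Negron}.

This raises the question: Do derived targets allow for any non-semisimple fully extended TQFT in dimension three or higher?

\medskip

We show that they do not.
Fix a field~$\Bbbk$ of characteristic zero.
By an \textsl{algebraic target} we mean a symmetric monoidal $(\infty,d)$-category $\cC(E)$ which depends functorially on a commutative dg $\Bbbk$-algebra~$E$, and in which closed $(d-2)$-manifolds give rise to $E$-linear stable categories (Definition~\ref{def:target}).
The standard derived targets are of this kind, among them the Morita 3-category of monoidal dg categories and the 3-category of presentable dg 2-categories.
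The choice $E=\Bbbk$ gives $\Z$-graded theories, and $E=\Bbbk[u^{\pm1}]$ with $|u|=2$ gives $\Z_2$-graded ones.
Our main result, proved as Theorems~\ref{thm:main} and~\ref{thm:local}, is:

\begin{quote}
\textsl{Let $\zz$ be a $\Z$- or $\Z_2$-graded fully extended framed TQFT of dimension $d\geqslant 3$ with algebraic target, whose categories on closed $(d-2)$-manifolds are compactly generated.
Then $\zz(Y\times S^1)$ is a finite semisimple category for every closed $(d-3)$-manifold~$Y$, and the algebra of local operators $\zz(S^{d-1})$ is semisimple.}
\end{quote}

Compact generation just says that these categories are derived categories of small dg categories.
We assume no t-structure and no bound on degrees, and we use the cobordism hypothesis only in dimension one.

\medskip

The proof has two parts.
In Section~\ref{sec:dg} we study a smooth and proper dg algebra over $\Bbbk[u^{\pm1}]$.
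We show that it is semisimple if it has a Calabi-Yau class of \textsl{weight zero} with respect to rescaling~$u$ (Theorem~\ref{thm:weightzero}).
For a sigma model this weight is minus one half of the dimension of the target, so the result says that a theory of central charge zero is semisimple.
We lift the algebra to a ring spectrum and compute the pole orders of the cyclotomic Frobenius map in terms of weights, in the spirit of theorems of Katz and Mazur \cite{Katz,Mazur}.
The use of Frobenius maps in this area goes back to the degeneration theorem of Kaledin \cite{Kaledin} and its proof by Mathew \cite{Mathew}.
Related methods in characteristic~$p$ have been developed for $\Z_2$-graded categories by Chen \cite{Chen1,Chen2}.

In Section~\ref{sec:TQFT} we show that extendability to the point forces weight zero.
The categorified Chern character of \cite{TV,HSS} spreads the category of the circle to an equivariant family over the loop space of the ground ring.
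Each of the two circles in a torus then yields a connection on the state space of the torus.
The Calabi-Yau class is flat for the first connection, and its weight is measured by the second.
A Hartogs-type argument shows that the two have the same residue (Proposition~\ref{prop:hartogs}).

We note two applications (Corollary~\ref{cor:RW}):
\begin{itemize}[itemsep=2pt]
\item
No Rozansky-Witten model of a compact manifold of positive dimension extends to the point with values in an algebraic target.
Remark~\ref{rem:scope} explains what this does and does not say about the conjectural 3-category of \cite{KR}.
\item
A Landau-Ginzburg model with a degenerate critical point is never the circle reduction of a fully extended 3-dimensional theory with algebraic target.
\end{itemize}

\section{Weights of Calabi-Yau classes}
\label{sec:dg}

This section contains the algebraic half of the proof.
We define weight zero in Section~\ref{subsec:def} and set up Frobenius maps in Section~\ref{subsec:frob}.
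Their pole orders are computed in Section~\ref{subsec:poles}, and semisimplicity is deduced in Section~\ref{subsec:ss}.

All constructions are derived.
Degrees are homological, and $\pi_*$ denotes homology.
We write $R=\Bbbk[u^{\pm1}]$ with $|u|=2$, so that dg algebras over~$R$ are $\Z_2$-graded dg algebras over~$\Bbbk$.

\subsection{Definition of weight zero}
\label{subsec:def}

A dg algebra~$A$ over~$R$ is \textsl{proper} if it is perfect over~$R$, and \textsl{smooth} if it is perfect over $\Ae=A\otimes_R A^{\op}$.
Throughout Section~\ref{sec:dg} we assume both.
We call~$A$ and $\Mod_A$ \textsl{semisimple} if $\pi_*A$ has no nonzero nilpotent graded ideal.
Then every module is a sum of shifts of finitely many simple ones, so the notion is Morita invariant.
We use the same terminology over~$\Bbbk$.

We need both the relative and the absolute Hochschild complex,
\begin{equation}
M=\HH(A/R) \quad\text{and}\quad N=\HH(A/\Bbbk)\,.
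\end{equation}
Each has a circle action with Connes operator~$B$, and each is a module over Hochschild cohomology $\HH^\bullet(A)=\HH^\bullet(A/R)$ by the cap product.
Since $\Mod_A$ is fully dualisable, $M$ is perfect over~$R$ and there is a perfect equivariant pairing $\langle-,-\rangle\colon \HH(A^{\op}/R)\otimes_R M\to R$.
Smoothness gives $M\cong\Hom_{\Ae}(A^!,A)$, where $A^!=\Hom_{\Ae}(A,\Ae)$ represents the inverse Serre functor.

\begin{definition}
A class $\omega\in\pi_0M$ is a \textsl{Calabi-Yau class} if the corresponding map $A^!\to A$ is invertible.
A class in $\pi_0M$ has \textsl{weight zero} if it is the image of a class in $\pi_0N$ which is annihilated by~$B$.
\end{definition}

If~$\omega$ is a Calabi-Yau class, then $z\mapsto z\omega$ is an isomorphism $\HH^{-*}(A)\to\pi_*M$.

The complex $LR:=\HH(R/\Bbbk)$ is $R\oplus R\sigma$, where $|\sigma|=1$ and $Bu^j=ju^j\sigma$.
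We have $M=N\otimes_{LR}R$.
Tensoring the sequence $R\sigma\to LR\to R$ with~$N$ gives an equivariant exact triangle
\begin{equation}
\label{eq:GM}
M[1]\stackrel{\iota}{\lra} N\lra M\stackrel{\partial}{\lra} M[2]\,.
\end{equation}
If $\tilde v\in\pi_*N$ has image~$v$, then $\iota(v)=\sigma\tilde v$.
Let $t$ be the generator of $H^2(BS^1)$, of degree $-2$.
On periodic cyclic homology $\pi_*M^{tS^1}$ we obtain the \textsl{Gauss-Manin connection} (cf.\ \cite{Getzler})
\begin{equation}
\nabla=t^{-1}\partial\,.
\end{equation}
As \eqref{eq:GM} is a module over the triangle for $A=R$, the operator~$\nabla$ obeys the Leibniz rule for the derivation $u\partial_u$, and it commutes with~$t$.
All of this also holds with a subring of~$\Q$ in place of~$\Bbbk$.

\begin{example}
Let~$A$ be obtained from a connected Calabi-Yau variety~$X$ of dimension~$2n$ by extending scalars from~$\Bbbk$ to~$R$.
For $\alpha\in\HH_{2j}(X)$ we have $B(u^{-j}\alpha)=-j\sigma u^{-j}\alpha$ in $\pi_*N$.
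Every Calabi-Yau class has a nonzero component with $j=n$, given by a volume form.
Hence it can have weight zero only if~$X$ is a point.
\end{example}

\subsection{Frobenius maps}
\label{subsec:frob}

We use the following facts about topological Hochschild homology, where~$p$ is a prime.

\begin{itemize}[leftmargin=2.8em]
\item[(T1)]
$\THH$ is a symmetric monoidal functor from small stable $\infty$-categories to cyclotomic spectra, and from $E$-linear categories to cyclotomic $\THH(E)$-modules for every commutative ring spectrum~$E$.
In particular there are natural, multiplicative, $S^1$-equivariant maps $\varphi_p\colon\THH\to\THH^{tC_p}$.
The composite $E\to\THH(E)\to\THH(E)^{tC_p}\to E^{tC_p}$ is the Tate diagonal followed by multiplication.
See \cite[Ch.\,IV]{NS} and \cite[Sect.\,2]{Mathew}.
\item[(T2)]
For a bimodule~$P$ over a ring spectrum~$\bA$ there is a map $\THH(\bA;P)\to\THH(\bA;P^{\otimes_\bA p})^{tC_p}$.
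It is natural in~$P$, and it equals~$\varphi_p$ for $P=\bA$ \cite{KMN}.
\item[(T3)]
A multiplicative filtration $F_\bullet\bA$ induces a filtration of $\THH(\bA)$ by spectra with circle action, and~$\varphi_p$ lifts to maps $F_n\THH(\bA)\to(F_{pn}\THH(\bA))^{tC_p}$ \cite[App.\,A]{AMMN}.
\item[(T4)]
For a complex~$P$ of abelian groups with circle action, $P^{tC_p}\cong P^{tS^1}/p$.
The Connes operator of the residual circle action is $\gamma t^{-1}\beta$, where~$\beta$ is the Bockstein operator and $\gamma\in\F_p^\times$ is independent of~$P$.
\end{itemize}

To see (T4), note that $P^{tC_p}\cong P^{tS^1}\otimes_{\Z^{tS^1}}\Z^{tC_p}$ by \cite[Lem.\,IV.4.12]{NS}, with the residual circle acting on the last factor.
There its Connes operator is a $\Z^{tS^1}$-linear endomorphism of $\Z^{tS^1}/p$ of degree one, hence a multiple of $t^{-1}\beta$.
Its fibre is the $S^1$-Tate construction of cochains on the sphere $S^3$ on which $S^1$ acts with weights $(p,p)$.
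This is $\Z^{tS^1}/p^2$, so the multiple is nonzero.

The next lemma is due to To\"en \cite{Toen} for ordinary rings.

\begin{lemma}
\label{lem:descent}
Let~$E$ be a filtered colimit of commutative ring spectra~$E_i$.
Every smooth and proper $E$-algebra is the base change of a smooth and proper $E_i$-algebra for some~$i$.
\end{lemma}

\begin{proof}
Smooth and proper algebras are compact objects in the category of algebras, and compact algebras are smooth and descend along filtered colimits \cite[Sect.\,7.3.5]{HA}.
So the given algebra~$A$ comes from a compact $E_i$-algebra~$A_i$.
After increasing~$i$, the perfect $E$-module~$A$ comes from a perfect $E_i$-module~$P_i$, and by compactness the left action of~$A$ comes from an action of~$A_i$ on~$P_i$.
Since~$A_i$ is smooth, $P_i$ is perfect over~$A_i$.
The perfect $A_i$-modules $P_i$ and~$A_i$ become isomorphic over~$E$, hence over some~$E_j$.
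Thus $A_j$ is proper.
\end{proof}

Suppose for now that $\Bbbk=\Q$.
Let~$\bR$ be the free commutative ring spectrum on a class~$u$ of degree two, with~$u$ and a positive integer~$m$ inverted.
It maps to $R'=\Z[\frac1m][u^{\pm1}]$, and its colimit over~$m$ is~$R$.
By Lemma~\ref{lem:descent}, for suitable~$m$ the algebra~$A$ comes from a smooth and proper $\bR$-algebra~$\bA$.
Put
\begin{equation}
A'=\bA\otimes_\bR R'\,,\quad M'=\HH(A'/R')\,,\quad N'=\HH(A'/\Z)\,.
\end{equation}
We enlarge~$m$ whenever convenient.
In particular we assume that $\pi_*M'$ is free over $\pi_*R'$.
Since $\THH(\bA)\otimes\Q=N$, we may also assume that finitely many given classes in $\pi_*N$, and relations between them, come from $\pi_*\THH(\bA)$.

For $p\nmid m$ consider the composite
\begin{equation}
\label{eq:psi}
\psi_p\colon \THH(\bA)\stackrel{\varphi_p}{\lra}\THH(\bA)^{tC_p}\lra (N')^{tC_p}\lra (M')^{tC_p}\,.
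\end{equation}
For $\bA=\bR$ it is a ring map from $\THH(\bR)$ to $K_p:=(R')^{tC_p}$.
With $\tau:=ut$ we have $\pi_*K_p=\F_p(\!(\tau)\!)[u^{\pm1}]$, a graded field in even degrees.

As a first application we obtain Hodge-to-de Rham degeneration, which was conjectured in \cite{KS} and proved for $\Z$-graded algebras in \cite{Kaledin}.
We need it for $\Z_2$-graded algebras, so we include a proof.
It adapts the duality argument of \cite{AMN,Mathew}.

\begin{lemma}
\label{lem:degeneration}
For every field~$\Bbbk$ of characteristic zero, the spectral sequence $\pi_*M[t]\Rightarrow\pi_*M^{hS^1}$ degenerates.
\end{lemma}

\begin{proof}
Suppose that there is a first nonzero differential.
By Lemma~\ref{lem:descent}, $A$ is defined over $\Bbbk_0[u^{\pm1}]$ for a finitely generated $\Q$-algebra $\Bbbk_0\subset\Bbbk$.
After localising~$\Bbbk_0$, Hochschild homology is free, so the differential is a matrix which commutes with base change.
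It is nonzero at some closed point.
Hence we may assume that~$\Bbbk$ is a number field.
As~$\Bbbk$ is then separable over~$\Q$, restriction of scalars preserves smoothness, properness and Hochschild complexes.
So we may assume $\Bbbk=\Q$.

The $LR$-module~$N$ is dualisable, hence perfect.
Now $LR$ is the endomorphism algebra of~$R$ as a module over $R[y]$ with $|y|=-2$.
So $\Perf(LR)$ is equivalent to the thick subcategory of $R[y]$-modules generated by~$R$.
Since $\pi_*R[y]$ is a graded principal ideal domain, the objects of this category are finite sums of shifts of the modules $R[y]/y^j$.
Therefore $N\cong N_0\oplus N_1[1]$, where $N_0$ and~$N_1$ are finite cell modules with only even cells.
For suitable~$m$ the $\THH(\bR)$-module $\THH(\bA)$ has a decomposition of the same form.
Its base change to any ring with even homotopy groups is free, of rank the total number~$r$ of cells.
Base change to~$R$ shows that~$r$ is the rank of~$M$.

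By (T1), the map
\begin{equation}
\THH(\bA)\otimes_{\THH(\bR)}K_p\lra (M')^{tC_p}\cong (M'/p)^{tS^1}
\end{equation}
induced by~$\psi_p$ and its analogue for $\bA^{\op}$ preserve the $K_p$-valued pairings.
The pairing on the left is perfect, so the map is injective on~$\pi_*$.
Thus $\pi_*(M'/p)^{tS^1}$ has rank at least~$r$, and the spectral sequence of $M'/p$ has no differentials.
This holds for all $p\nmid m$.
But the first nonzero differential for~$M'$ stays nonzero modulo almost all~$p$, a contradiction.
\end{proof}

For $\Bbbk=\Q$ it follows that a basis of $\pi_*M'$ lifts to $\pi_*(M')^{hS^1}$.
Hence~$M'$ is equivariantly a finite sum of copies of $R'$ and $R'[1]$ with trivial action.
We put
\begin{equation}
\Lambda=\pi_0(M')^{hS^1}\,,\quad V=\pi_0(M')^{tS^1}=\Lambda[\tau^{-1}]\,.
\end{equation}
Then~$\Lambda$ is free over $\Z[\frac1m][\![\tau]\!]$, with $\Lambda/\tau=\pi_0M'$ and $V/p=\pi_0(M')^{tC_p}$.
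For $f\in V/p$ let $\val f$ be the supremum of all~$j$ with $f\in\tau^j(\Lambda/p)$.

\subsection{Pole orders}
\label{subsec:poles}

In this subsection $\Bbbk=\Q$, and we assume that $\pi_*N\to\pi_*M$ is surjective.
The same then holds for $A^{\op}$, which has the same Hochschild complexes with the circle reversed.

By assumption~$\partial$ vanishes on $\pi_*M'$.
So~$\nabla$ preserves~$\Lambda$, and it induces an endomorphism~$\mu$ of $\pi_0M'$ and of $\pi_0M$.
We call the eigenvalues of~$\mu$ the \textsl{weights} of~$A$.
On $\tau^j\Lambda/\tau^{j+1}\Lambda$ the connection acts as $j+\mu$.
Computing the boundary map of~\eqref{eq:GM} to first order in~$t$ gives
\begin{equation}
\label{eq:Bmu}
B\tilde v=\iota(\mu v)
\end{equation}
for every lift $\tilde v\in\pi_0N$ of $v\in\pi_0M$.
Since~$\iota$ is injective on~$\pi_*$, a class of weight zero lies in the kernel of~$\mu$.

For $v\in\pi_0M$ we choose a lift~$\tilde v$ and put $\psi_p(v):=\psi_p(\tilde v)\in V/p$.
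Two lifts differ by a multiple of~$\sigma$, and $\psi_p(\sigma)\in\pi_1K_p=0$.
So $\psi_p(v)$ is well defined for almost all~$p$.

\begin{lemma}
\label{lem:F}
Let $v\in\pi_0M$, $w\in\pi_0\HH(A^{\op}/R)$ and $z\in\HH^0(A)$.
The following hold for almost all~$p$.
\begin{itemize}[leftmargin=2.8em]
\item[(F1)]
$\langle\psi_p(w),\psi_p(v)\rangle$ is the reduction of $\langle w,v\rangle\in\Q$ modulo~$p$.
\item[(F2)]
$\val\psi_p(v)\geqslant -Cp$, with a constant~$C$ independent of~$p$.
\item[(F3)]
$\val\psi_p(zv)\geqslant\val\psi_p(v)$.
If~$z$ is nilpotent, then $\val\psi_p(zv)\geqslant\val\psi_p(v)+1$.
\item[(F4)]
$\nabla\psi_p(v)=0$.
If $\mu v=av$ with $a\in\Q$, and $f\in V$ lifts $\psi_p(v)$, then the reduction of $p^{-1}\nabla f-af$ lies in $\nabla(V/p)$.
\end{itemize}
\end{lemma}

\begin{proof}
(F1)
The pairing $\THH(\bA^{\op})\otimes\THH(\bA)\to\THH(\bR)$ is cyclotomic by (T1).
As $\pi_0\THH(\bR)\otimes\Q=\Q$, for suitable~$m$ it sends $\tilde w\otimes\tilde v$ to the scalar $\langle w,v\rangle$.
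The ring map~$\psi_p$ preserves scalars.

\medskip\noindent
(F2)
Filter~$\bA$ by its $(-n)$-connective covers $F_n\bA$.
The induced filtration of $\THH(\bA)$ is exhaustive, and $F_n\THH(\bA)$ is $(-n)$-connective.
The class~$\tilde v$ comes from $F_n\THH(\bA)$ for some~$n$ independent of~$p$.
By (T3), $\psi_p(v)$ comes from the Tate construction of the $(-pn)$-connective cover of~$M'$.
Since~$M'$ is a sum of shifts of~$R'$ with trivial action, such classes have valuation at least $-pn/2$.

\medskip\noindent
(F3)
For suitable~$m$, the class~$z$ lifts to an $\bR$-linear endomorphism of the bimodule~$\bA$.
By (T2), $\psi_p(zv)$ is the image of $\psi_p(v)$ under the map induced by $z^{\otimes p}$.
This is a $C_p$-equivariant $R'$-linear endomorphism of $M'\cong\HH(A'/R';(A')^{\otimes_{A'}p})$, and its underlying map is the cap product with~$z^p$.
So it is a matrix over $\pi_*(R')^{hC_p}=\pi_*R'[\![t]\!]/(pt)$ whose constant term is the matrix of~$z^p$.
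Hence it preserves $\Lambda/p$, and it is divisible by~$\tau$ if $z^p=0$.

\medskip\noindent
(F4)
Let $\xi\in\pi_0((N')^{tS^1}/p)$ be the image of~$\tilde v$ under the first two maps in~\eqref{eq:psi}.
It lifts $\psi_p(v)$, so $\partial\psi_p(v)=0$.
We claim that
\begin{equation}
\label{eq:bockstein}
\beta\xi=\iota(t\,p^{-1}\nabla f)\,,
\end{equation}
for a suitable sign convention for~$\beta$.
Indeed, $\partial f=t\nabla f$ is divisible by~$p$.
So~$f$ lifts to a chain in $(N')^{tS^1}$ whose boundary is~$p$ times a cycle representing the right-hand side.
Modulo~$p$ this chain is a cycle, and it differs from~$\xi$ by a class in the image of~$\iota$.
Such classes have zero Bockstein because $\pi_*(M')^{tS^1}$ is torsion-free.

Let $\eta\in\pi_2\HH(R'/\Z)^{tC_p}$ be the corresponding image of~$u$.
It is invertible.
By (T1), its image $\psi_p(u)$ comes from the Tate construction of the $p$-th power map $\Z[2]^{\otimes p}\to R'$.
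As~$R'$ is strictly commutative, this map is the inclusion of $\Z u^p$ with trivial action.
So $\psi_p(u)$ is a scalar multiple of $u^pt^{p-1}$.
Since $p^{-1}\nabla$ fixes $u^pt^{p-1}$, formula~\eqref{eq:bockstein} for $A=R$ reads $\beta\eta=t\sigma\eta$.

By~\eqref{eq:Bmu} we have $u\cdot B\tilde v=a\cdot Bu\cdot\tilde v$, and for suitable~$m$ this holds in $\pi_*\THH(\bA)$.
Applying (T1) and (T4) gives $\eta\cdot\beta\xi=a\cdot\beta\eta\cdot\xi$.
Hence $\beta\xi=at\sigma\xi=\iota(atf)$.
Comparing with~\eqref{eq:bockstein}, we find that $t(p^{-1}\nabla f-af)$ lies in $\ker\iota=\operatorname{im}\partial$ modulo~$p$.
\end{proof}

The equivariant cap product in the proof of (F3) is of the kind studied in \cite{Chen1,Chen2}.
Its compatibility with the Frobenius map is a form of Rezchikov's noncommutative Cartier formula.

\begin{proposition}
\label{prop:poles}
The operator~$\mu$ is diagonalisable over~$\Q$.
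If $v\neq0$ and $\mu v=av$, then for almost all~$p$ there is a weight~$a_p$ of~$A$ with
\begin{equation}
\label{eq:poles}
\val\psi_p(v)=pa-a_p\,.
\end{equation}
\end{proposition}

\begin{proof}
Apply~$\psi_p$ to a basis of $\pi_0M$.
By (F1) and (F4), for almost all~$p$ this gives a basis of $V/p$ over $\F_p(\!(\tau)\!)$ consisting of flat vectors.
In this basis $\nabla=\tau\partial_\tau$, so $\nabla^p=\nabla$ on $V/p$.
Thus $\mu^p\equiv\mu$ modulo~$p$.
It follows that the minimal polynomial of~$\mu$ splits into distinct linear factors modulo almost all primes.
By Chebotarev's theorem it does so over~$\Q$.
We enlarge~$m$ so that the eigenspace decomposition is defined over $\Z[\frac1m]$ and distinct weights are distinct modulo every $p\nmid m$.

Let $j=\val\psi_p(v)$, and choose~$w$ with $\langle w,v\rangle\neq0$.
The pairing is defined on homotopy fixed points, so (F1) gives
\begin{equation}
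\label{eq:dualbound}
\val\psi_p(v)+\val\psi_p(w)\leqslant 0\,.
\end{equation}
Together with (F2) for~$A$ and~$A^{\op}$, this shows $|j|\leqslant Cp$ for some~$C$ independent of~$p$.

The leading coefficient $e\in\pi_0M'/p$ of $\psi_p(v)$ is nonzero, and $(j+\mu)e=0$ by flatness.
So~$e$ lies in the eigenspace of the unique weight~$a_p$ with $j+a_p\equiv0$ modulo~$p$.
Choose a lift $f\in\tau^j\Lambda$ of $\psi_p(v)$ whose leading coefficient is an eigenvector for~$a_p$.
The reduction~$g$ of $p^{-1}\nabla f-af$ then lies in $\tau^j(\Lambda/p)$, and its coefficient of~$\tau^j$ is
\begin{equation}
\label{eq:leading}
\Big(\frac{j+a_p}{p}-a\Big)\,e\,.
\end{equation}
By (F4) and $\nabla^p=\nabla$ we have $g=\nabla^{p-1}g$.
Since $j+\mu$ annihilates~$e$, the coefficient~\eqref{eq:leading} vanishes.
Hence the rational number $j+a_p-pa$ is divisible by~$p^2$.
It has bounded denominator and size $O(p)$, so it is zero for large~$p$.
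\end{proof}

\subsection{Semisimplicity}
\label{subsec:ss}

We return to an arbitrary field~$\Bbbk$ of characteristic zero.

\begin{theorem}
\label{thm:weightzero}
A smooth and proper dg algebra over $\Bbbk[u^{\pm1}]$ with a Calabi-Yau class of weight zero is semisimple.
\end{theorem}

\begin{proof}
Let~$\omega$ be the class, and let $\tilde\omega\in\pi_0N$ be a lift with $B\tilde\omega=0$.
We first show that $\HH^0(A)$ has no nonzero nilpotent elements.

Suppose that $\Bbbk=\Q$.
Every class in $\pi_*M$ has the form $z\omega$ and lifts to $z\tilde\omega$, so Section~\ref{subsec:poles} applies.
By~\eqref{eq:poles}, $\val\psi_p(\omega)$ is bounded as~$p$ varies.
If $v=z\omega$ is an eigenvector of weight~$a$, then (F3) shows that $pa-a_p$ is bounded below.
Hence $a\geqslant0$.
Likewise all weights of $A^{\op}$ are non-negative.
Now choose an eigenvector~$w$ for $A^{\op}$, of weight~$b$, with $\langle w,v\rangle\neq0$.
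Then \eqref{eq:poles} and \eqref{eq:dualbound} give $a+b\leqslant0$.
So all weights vanish, and $\mu=0$.
By~\eqref{eq:poles}, every nonzero $v\in\pi_0M$ satisfies $\val\psi_p(v)=0$ for almost all~$p$.
If~$z$ is nilpotent, then $\val\psi_p(z\omega)\geqslant1$ by (F3).
Hence $z\omega=0$ and $z=0$.

For general~$\Bbbk$, suppose that $z\neq0$ is nilpotent.
The data $A,\tilde\omega,z$ are defined over a finitely generated $\Q$-subalgebra of~$\Bbbk$.
After enlarging it, $B\tilde\omega=0$, the class~$z$ is nilpotent, $\omega$ is a Calabi-Yau class, and Hochschild cohomology is free.
Specialise to a closed point where $z\neq0$, and restrict scalars to~$\Q$ as in the proof of Lemma~\ref{lem:degeneration}.
This contradicts the previous paragraph.

To finish the proof we may assume that~$\Bbbk$ is algebraically closed.
The Serre functor of $\Perf(\Ae)$ is trivial.
So the graded commutative algebra $\HH^\bullet(A)$ has a perfect even pairing which factors through its product.
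A product of two odd elements is even and nilpotent, hence zero.
Therefore $\HH^\bullet(A)$ is even, and it is a product of copies of $\pi_*R$.
Passing to a factor of~$A$, we may assume that there is a single copy.

Now~$A$ is an exceptional object of $\Perf(\Ae)$.
The resulting semiorthogonal decomposition is orthogonal because the Serre functor is trivial.
But $\HH^0(\Ae)=\Bbbk$ by the K\"unneth formula, so $\Perf(\Ae)$ is indecomposable.
Hence $\Perf(\Ae)\cong\Perf(R)$, and $\pi_*A\otimes_{\pi_*R}\pi_*A^{\op}$ is a graded matrix algebra.
In particular $\pi_*A$ has no nonzero nilpotent graded ideal.
\end{proof}

\section{Extended TQFTs with values in algebraic targets}
\label{sec:TQFT}

We now show that the hypothesis of Theorem~\ref{thm:weightzero} follows from extendability to the point.
Section~\ref{subsec:targets} introduces the targets and associates a family over the loop space to each fully dualisable object.
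The 3-dimensional theorem is proved in Section~\ref{subsec:three}.
Local operators, higher dimensions and examples are treated in Section~\ref{subsec:general}.

\subsection{Algebraic targets}
\label{subsec:targets}

For a commutative dg $\Bbbk$-algebra~$E$, let $\PrL_E$ be the symmetric monoidal $(\infty,2)$-category of presentable stable $E$-linear categories and colimit-preserving functors.
For a symmetric monoidal $(\infty,d)$-category~$\cB$, let $\Omega\cB$ be the endomorphism category of its unit.
A dualisable object~$x$ has a \textsl{dimension} $\dim x\in\Omega\cB$, the trace of its identity.
If~$x$ is the value of a TQFT on the point, then $\dim x$ is the value on the circle with its rotation-invariant framing.

\begin{definition}
\label{def:target}
A $d$-dimensional \textsl{algebraic target} is a functor~$\cC$ from the $\infty$-category of commutative dg $\Bbbk$-algebras to symmetric monoidal $(\infty,d)$-categories, together with symmetric monoidal functors $\Omega^{d-2}\cC(E)\to\PrL_E$ which are natural in~$E$.
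\end{definition}

We use these functors to regard objects of $\Omega^{d-2}\cC(E)$ as categories.
They need not be equivalences.

\begin{example}
\label{ex:targets}
Extension of scalars makes each of the following an algebraic target:
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item
the Morita category of $E_{d-2}$-algebras in $\PrL_E$ \cite{Haugseng,JFS}, whose objects for $d=3$ are monoidal dg categories,
\item
the Morita category of $E_{d-1}$-algebras in $\Mod_E$,
\item
the category of presentable $E$-linear $(d-1)$-categories \cite{Stefanich}.
\end{enumerate}
\end{example}

We need the trace functor of \cite{TV}, in the higher categorical form of \cite[Sect.\,2]{HSS}.
For a symmetric monoidal $(\infty,n)$-category~$\cB$, let $\cB^{\mathrm{adj}}$ be the $(\infty,n-1)$-category of dualisable objects and right adjointable morphisms.
There is a symmetric monoidal functor
\begin{equation}
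\label{eq:trace}
\tr\colon\Fun(S^1,\cB^{\mathrm{adj}})\lra\Omega\cB
\end{equation}
which sends an object with an automorphism to the trace of that automorphism.
It is natural in~$\cB$ and invariant under rotation of~$S^1$.
For $\cB=\PrL_E$ its restriction to constant loops is $\HH(-/E)$ with Connes's circle action \cite[Sect.\,4]{HSS}.

For a space~$K$ we write $K\otimes R$ for the tensor in commutative dg $\Bbbk$-algebras, so that $LR=S^1\otimes R$.
Let
\begin{equation}
\cP=(\PrL_{LR})^{hS^1}
\end{equation}
be the 2-category of $S^1$-equivariant $LR$-linear categories.
The \textsl{fibre} of $\widetilde\cA\in\cP$ is $\widetilde\cA\otimes_{LR}R$.
It is an $R$-linear category with circle action.

\begin{lemma}
\label{lem:family}
Let~$\cC$ be a 3-dimensional algebraic target, and let $x\in\cC(R)$ be fully dualisable.
Then $\dim x$ is the fibre of a fully dualisable object $\widetilde\cA\in\cP$ whose Serre automorphism satisfies $S^2\cong1$ in~$\cP$.
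\end{lemma}

\begin{proof}
Let $\cD(E)\subset\cC(E)^{\mathrm{adj}}$ be the $(\infty,2)$-category underlying the fully dualisable part of $\cC(E)$.
The object~$x$ is fully dualisable in $\cD(R)$.
In $\cC(R)$ the units and counits of the adjunctions for $\mathrm{ev}_x$ have adjoints themselves.
Hence the left and right adjoints of $\mathrm{ev}_x$ are isomorphic, which means $S_x^2\cong1$ \cite[Ch.\,1]{DSPS}.

The tautological $S^1$-family of maps $R\to LR$ gives the first arrow in
\begin{equation}
\cD(R)\lra\Fun(S^1,\cD(LR))\stackrel{\tr}{\lra}\Omega\cC(LR)\lra\PrL_{LR}\,.
\end{equation}
Let the circle act trivially on $\cD(R)$, on the second term through both $S^1$ and $LR$, and on the last two terms through $LR$.
All arrows are equivariant, the middle one by naturality and invariance of~\eqref{eq:trace}.
We obtain a symmetric monoidal 2-functor $\cD(R)\to\cP$, and we let~$\widetilde\cA$ be the image of~$x$.
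Such a functor preserves full dualisability and Serre automorphisms.
After base change along $LR\to R$ the family of maps becomes constant, so the fibre is $\dim x$.
\end{proof}

This is the only step in which the target plays a role.

\subsection{Three-dimensional case}
\label{subsec:three}

A compactly generated fully dualisable object of $\PrL_R$ is of the form $\Mod_A$ with~$A$ smooth and proper.
For $\widetilde\cA\in\cP$ dualisable with fibre $\Mod_A$, we say that a class in $\pi_0\HH(A/R)$ \textsl{extends over}~$\widetilde\cA$ if it comes from $\pi_0\HH(\widetilde\cA/LR)^{hS^1}$.
Here the circle acts through the equivariant structure of~$\widetilde\cA$, and not by Connes's action.

If $S\cong1$ in Lemma~\ref{lem:family}, then~$A$ has a Calabi-Yau class which extends over~$\widetilde\cA$.
In general we first pass to a finite orbifold.

\begin{lemma}
\label{lem:orbifold}
Let $\widetilde\cA\in\cP$ be fully dualisable with $S^2\cong1$ and with compactly generated fibre.
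Then the fibre is $\Mod_A$ for a smooth and proper dg algebra~$A$ with an action of $G=\Z_4$, such that $A\rtimes G$ has a Calabi-Yau class which extends over a dualisable object of~$\cP$.
\end{lemma}

\begin{proof}
Let~$\mathcal G$ be the space of automorphisms of~$\widetilde\cA$ in~$\cP$.
The class of $S^{-1}$ defines a homomorphism $G\to\Z_2\to\pi_0\mathcal G$.
The first obstruction to lifting it to an action of~$G$ is inflated from $H^3(\Z_2,\pi_1\mathcal G)$.
Every class in this group is the product of a class in~$H^1$, which is 2-torsion, with the generator of $H^2(\Z_2,\Z)$.
This generator inflates to twice a class, so the obstruction vanishes.
The higher obstructions vanish since $\pi_i\mathcal G$ is a $\Q$-vector space for $i\geqslant2$.
Thus~$G$ acts on~$\widetilde\cA$, with a generator~$g$ acting as~$S^{-1}$.

The coinvariants $\widetilde\cA_{hG}$ are dualisable, and the functor $q\colon\widetilde\cA\to\widetilde\cA_{hG}$ has a colimit-preserving right adjoint \cite[Sect.\,1]{Efimov}.
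So the isomorphism $qg\cong q$ induces an equivariant map
\begin{equation}
\Hom(S^{-1},g)\cong\tr(g)\lra\HH(\widetilde\cA_{hG}/LR)\,.
\end{equation}
The image of the isomorphism $S^{-1}\cong g$ is an invariant class.
Let~$\omega$ be its restriction to the fibre.

Let~$A$ be the endomorphism algebra of the sum of the $G$-translates of a compact generator.
We may take the action of~$G$ on~$A$ to be strict.
The fibre of $\widetilde\cA_{hG}$ is the category of modules over $A^+=A\rtimes G$.
The bimodule~$A^+$ is the summand of $G$-coinvariants in $A^+\otimes_AA^+$.
Hence~$A^+$ is smooth and proper, and $(A^+)^!\cong(A^+\otimes_AA^!\otimes_AA^+)^G$.
Averaging over~$G$ identifies this with $A^!\otimes_AA^+$.

The class~$\omega$ is the image of a class $\omega_0\in\pi_0\HH(A/R;Ag)$ which represents an isomorphism $A^!\to Ag$.
Under the above identification, $\omega\colon(A^+)^!\to A^+$ is therefore $\sum_{h\in G}(h\cdot\omega_0)\otimes_A1$.
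But~$g$ acts trivially on its own twisted Hochschild homology, by the paracyclic identity $1-g=bB+Bb$.
So this map is $4\,\omega_0\otimes_A1$, which is invertible.
\end{proof}

Now let $\widetilde\cA\in\cP$ be any dualisable object whose fibre is $\Mod_A$ with~$A$ smooth and proper.
The torus $T=S^1_1\times S^1_2$ acts on $M=\HH(A/R)$.
The first circle acts through its action on $\Mod_A$, and the second is Connes's circle.
We write $H^\bullet(BT)=\Bbbk[t_1,t_2]$ and $H=\pi_*M^{hT}$.

\begin{lemma}
\label{lem:torus}
We have $H\cong\pi_*M[\![t_1,t_2]\!]$.
In particular $\pi_*M^{hS^1_1}=H/t_2$ and $\pi_*M^{hS^1_2}=H/t_1$.
\end{lemma}

\begin{proof}
We first claim that for all $n\in\Z$, the restriction of~$M$ to the circle of slope $(n,1)$ in~$T$ is isomorphic to its restriction to~$S^1_2$.
Let~$\mathcal Y$ be the space of dualisable $R$-linear categories, with free loop space $\mathcal{LY}$.
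By~\eqref{eq:trace}, the trace is a local system of $R$-modules on $(\mathcal{LY})_{hS^1}$.
The restriction in question is its pullback along
\begin{equation}
BS^1\lra\mathcal Y\times BS^1\lra(\mathcal{LY})_{hS^1}\,,
\end{equation}
where $BS^1\to\mathcal Y$ classifies the $n$-th power of the action on $\Mod_A$.
This composite is a section of $(\mathcal{LY})_{hS^1}\to BS^1$.
The space of sections is $(\mathcal{LY})^{hS^1}\cong\mathcal Y$, and for every~$n$ our section lies in the component of $\Mod_A$.
This proves the claim.

Suppose that the spectral sequence for $M^{hT}$ has a first nonzero differential.
It has the form $\sum_i t_1^it_2^{r-i}D_i$ with endomorphisms~$D_i$ of $\pi_*M$.
On the circle of slope $(n,1)$ it restricts to $t^r\sum_i n^iD_i$.
By the claim and Lemma~\ref{lem:degeneration}, this vanishes for all~$n$.
So all~$D_i$ vanish, a contradiction.
Hence a basis of $\pi_*M$ lifts to~$H$, and the action of~$T$ is trivial.
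\end{proof}

\begin{proposition}
\label{prop:hartogs}
Every class $\omega\in\pi_0M$ which extends over~$\widetilde\cA$ has weight zero.
\end{proposition}

\begin{proof}
The complex $\widetilde N=\HH(\widetilde\cA/\Bbbk)$ is a $T$-equivariant module over $\HH(LR/\Bbbk)=T\otimes R$.
For a quotient~$K$ of~$T$, let $N_K$ be its base change to $K\otimes R$.
Write $K_i$ for the projection of~$T$ onto its $i$-th factor.
Then
\begin{equation}
N_{\mathrm{pt}}=M\,,\quad N_{K_1}=\HH(\widetilde\cA/LR)\,,\quad N_{K_2}=\HH(A/\Bbbk)=N\,.
\end{equation}
These are the usual base change formulas for Hochschild homology.
They pass from compactly generated to dualisable categories because both sides are localising invariants \cite{Efimov}.

Let $C(K)$ be the cone of $C_*(K;\Bbbk)\to\Bbbk$.
The cotangent complex of~$R$ is free on $\mathrm du/u$, so the relative cotangent complex of $K\otimes R\to R$ is $R\otimes C(K)$.
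The universal derivation $R\to R\otimes C(K)$ is linear over $K\otimes R$ and natural in~$K$.
Tensoring it with~$\widetilde N$ gives $T$-equivariant maps
\begin{equation}
\partial_K\colon M\lra M\otimes C(K)\,.
\end{equation}
If~$K$ is a circle, then $C(K)=\Bbbk[2]$, and $K\otimes R=R\oplus R\sigma$ is the fibre of the universal derivation.
So $N_{K_i}$ is the fibre of $\partial_i:=\partial_{K_i}\colon M\to M[2]$.

By naturality $\partial_i=(1\otimes c_i)\circ\partial_T$, where $c_i\colon C(T)\to C(K_i)=\Bbbk[2]$.
Equivariant maps from $C(T)$ to shifts of~$\Bbbk$ are classified by $H^\bullet_T(\mathrm{pt},T)$, which is the ideal $(t_1,t_2)\subset\Bbbk[t_1,t_2]$.
The map~$c_i$ corresponds to the Euler class~$t_i$.
Hence $t_2c_1=t_1c_2$, and on~$H$ we have
\begin{equation}
t_2\,\partial_1=t_1\,\partial_2\,.
\end{equation}
By Lemma~\ref{lem:torus}, $(t_1,t_2)$ is a regular sequence on~$H$.
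So there is a unique $\Bbbk[t_1,t_2]$-linear map $D\colon H\to H$ with
\begin{equation}
\partial_1=t_1D\quad\text{and}\quad\partial_2=t_2D\,.
\end{equation}

By assumption~$\omega$ lifts to a class in $H/t_2$ which comes from $(N_{K_1})^{hS^1_1}$ and is therefore annihilated by~$\partial_1$.
Lift it further to $h\in H$.
Then $t_1Dh\in t_2H$, so $Dh\in t_2H$ and $\partial_2h\in t_2^2H$.
Now restrict to the second circle.
The image of~$h$ in $\pi_0(M^{hS^1_2}/t_2^2)$ is annihilated by~$\partial_2$, so it lifts to $\pi_0(N^{hS^1_2}/t_2^2)$.
The underlying class in $\pi_0N$ lifts~$\omega$ and is annihilated by~$B$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let~$\cC$ be a 3-dimensional algebraic target, and let~$x$ be a fully dualisable object of $\cC(\Bbbk)$ or $\cC(\Bbbk[u^{\pm1}])$.
If the category $\dim x$ is compactly generated, then it is semisimple.
\end{theorem}

\begin{proof}
A dg algebra over~$\Bbbk$ is semisimple if its base change to~$R$ is, so we may assume $x\in\cC(R)$.
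By Lemmas~\ref{lem:family} and~\ref{lem:orbifold} we have $\dim x\cong\Mod_A$, where $A\rtimes G$ has a Calabi-Yau class which extends over an object of~$\cP$.
By Proposition~\ref{prop:hartogs} this class has weight zero.
So $A\rtimes G$ is semisimple by Theorem~\ref{thm:weightzero}.
The graded radical of $\pi_*A$ is $G$-invariant and generates a nilpotent ideal in $\pi_*A\rtimes G$.
Hence it is zero.
\end{proof}

\begin{example}
Let~$\mathcal T$ be the ind-completion of a small pretriangulated monoidal dg category, graded by $\Z$ or~$\Z_2$.
Its dimension in the Morita 3-category is the cocentre $\mathcal T\otimes_{\mathcal T\otimes\mathcal T^{\mathrm{rev}}}\mathcal T$.
This is a colimit of compactly generated categories along functors which preserve compact objects, so it is compactly generated.
Hence~$\mathcal T$ can be fully dualisable only if its cocentre is semisimple.
\end{example}

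\subsection{General case}
\label{subsec:general}

Let~$\zz$ be a fully extended framed TQFT of dimension~$d$.
Its \textsl{algebra of local operators} is $\pi_*\zz(S^{d-1})$, where the sphere is framed as the boundary of a ball in~$\R^d$.
The product is given by a ball with two smaller balls removed.

\begin{theorem}
\label{thm:local}
Let~$\cC$ be an algebraic target of dimension $d\geqslant3$, let~$E$ be~$\Bbbk$ or $\Bbbk[u^{\pm1}]$, and let
\begin{equation}
\zz\colon\Bord^{\mathrm{fr}}_d\lra\cC(E)
\end{equation}
be a TQFT which assigns compactly generated categories to closed $(d-2)$-manifolds.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item
For every closed $d$-framed $(d-3)$-manifold~$Y$, the category $\zz(Y\times S^1)$ is semisimple, where the circle has its invariant framing.
\item
The algebra of local operators is semisimple and concentrated in even degrees.
\end{enumerate}
\end{theorem}

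\begin{proof}
The functor $\Omega^{d-3}\cC$ is a 3-dimensional algebraic target.
The object $\zz(Y)$ is fully dualisable in $\Omega^{d-3}\cC(E)$, and its dimension is $\zz(Y\times S^1)$.
So (i) follows from Theorem~\ref{thm:main}.

For (ii), embed $S^1\times D^2$ in~$\R^3$ along a round circle, letting the disc rotate once.
The induced framing differs from the product framing by two full rotations.
Since $\pi_1\mathrm{SO}(3)=\Z_2$, the two framings are homotopic.
Next take $Y=T^{d-3}$, framed by an embedding $Y\times\R^3\subset\R^d$.
Altogether we obtain a framed embedding of the connected manifold $U=Y\times S^1\times D^2$ into a ball $D^d$.

Reducing~$\zz$ on $Y\times S^1$ gives a fully extended 2-dimensional theory.
Its algebra of local operators $\pi_*\zz(\partial U)$ is the Hochschild cohomology of $\zz(Y\times S^1)$.
By~(i) this is the graded centre of a semisimple algebra in characteristic zero, so it has no nonzero nilpotent elements.

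Removing a small ball from~$U$ gives a bordism $S^{d-1}\to\partial U$.
It induces an algebra map $\pi_*\zz(S^{d-1})\to\pi_*\zz(\partial U)$, because two removed balls can be moved into a common ball.
Its composite with the bordism $D^d\setminus U$ is a cylinder, so the map is injective.
Hence the graded commutative algebra $\pi_*\zz(S^{d-1})$, which has finite rank over $\pi_*E$, has no nonzero nilpotent elements.
This implies~(ii).
\end{proof}

A theory on bordisms with orientations, spin structures or $p_1$-structures restricts to a framed one.
So the theorem applies to all of these.

\begin{corollary}
\label{cor:RW}
Let~$\cC$ be a 3-dimensional algebraic target over $\Bbbk=\mathbb C$.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item
Let~$X$ be a compact holomorphic symplectic manifold of positive dimension.
No TQFT as in Theorem~\ref{thm:local} has $H^\bullet(X,\mathcal O_X)\otimes\pi_*R$ as its algebra of local operators.
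\item
Let~$X$ be a smooth projective variety of positive dimension.
No fully dualisable object of $\cC(R)$ has the $\Z_2$-graded derived category of~$X$ as its dimension.
\item
Let $W\in\mathbb C[\![x_1,\dots,x_n]\!]$ be an isolated singularity with Milnor number greater than one.
No fully dualisable object of $\cC(R)$ has the category of matrix factorisations of~$W$ as its dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
In~(i), the top cohomology of~$\mathcal O_X$ is nonzero by Serre duality, and it squares to zero.
In~(ii), a skyscraper sheaf has a nontrivial exterior algebra as its endomorphism algebra.
In~(iii), Hochschild cohomology is the Jacobi algebra of~$W$ \cite{Dyckerhoff}, which is local of dimension greater than one.
The categories in (ii) and~(iii) are thus compactly generated and not semisimple.
\end{proof}

\begin{remark}
\label{rem:scope}
\begin{enumerate}[label=(\roman*),itemsep=2pt]
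\item
By Corollary~\ref{cor:RW}, the Rozansky-Witten model of a projective symplectic variety of positive dimension cannot be obtained from a fully dualisable monoidal dg category or presentable dg 2-category.
This applies to any candidate for its 2-category of boundary conditions.
\item
The expectation in \cite{BCR} concerns a different target, namely the conjectural 3-category of all Rozansky-Witten models sketched in \cite{KR}.
We do not exclude that such a 3-category exists over the single ring $\mathbb C[u^{\pm1}]$.
But if a projective~$X$ of positive dimension is fully dualisable in it, with the expected value on the circle, then it is not part of an algebraic target.
Nor does it map to one by a symmetric monoidal functor preserving that value.
\item
Lemma~\ref{lem:family} needs the value on the point.
Our results therefore do not obstruct Rozansky-Witten models as theories of circles, surfaces and 3-manifolds, as envisaged in \cite{RobertsWillerton}.
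They also do not apply in dimension two, where there is no circle left to reduce on, in agreement with the examples of \cite{CMM}.
\end{enumerate}
\end{remark}

\end{document}
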